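\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sch}{\mathscr S}
\newcommand{\bb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\sg}{\mathsf s}
\newcommand{\tr}{\partial_t+v\cdot\nabla_x}

\title[Boltzmann equation without cut-off at finite energy]{Cauchy theory at finite energy for the inhomogeneous Boltzmann equation for hard potentials without cut-off}
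\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann equation without angular cut-off on the torus, for all hard potentials $0<\gamma\le1$ and all angular singularities $0<s<1$. We prove existence, uniqueness, instantaneous smoothing and exponential convergence to equilibrium for data of finite energy that are close to a Maxwellian in $L^1_vL^\infty_x(\jb v^k)$, with $k>\gamma+2s$. The data need no regularity, boundedness or finite entropy. For inverse power laws one can take $k=1$, a weight below the energy. The rate is arbitrarily close to the spectral gap. The key step is a maximal regularity estimate in $L^1_v$ that is uniform for large velocities. It is obtained by comparing the linearized dynamics with a random walk on the group of similarities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
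We consider, for $x$ in the torus $\T^3$ of unit volume and $v\in\R^3$, the equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0\ge0,
\end{equation}
where
\[
Q(g,f)=\int_{\R^3\times\mathbb S^2}|v-v_*|^\gamma\,b(\cos\theta)\,(g'_*f'-g_*f)\,d\sigma\,dv_* .
\]
Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The function $b$ is measurable and vanishes for $\theta>\pi/2$. We assume
\[
0<\gamma\le1,\qquad 0<s<1,\qquad
c_b\,\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le c_b^{-1}\theta^{-1-2s}\quad(0<\theta\le\pi/2),
\]
and we put
\[
k_0:=\gamma+2s .
\]
A repulsive potential $r^{1-q}$ with $q>5$ gives $k_0=\frac{q-3}{q-1}<1$. The datum has finite energy and is normalized by
\begin{equation}\label{eq:norm}
\iint f_0\,(1,v,|v|^2)\,dx\,dv=(1,0,3).
\end{equation}
The corresponding equilibrium is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

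\subsection{Notations and function spaces}
Let $\jb v=(1+|v|^2)^{1/2}$. For $p\in\{1,\infty\}$, the space $E^p_\ell=L^1_vL^p_x(\jb v^\ell)$ has the norm
\[
\|u\|_{p,\ell}=\int_{\R^3}\|u(\cdot,v)\|_{L^p(\T^3)}\,\jb v^\ell\,dv .
\]
When $p$ is fixed or irrelevant we write $\|u\|_\ell$, and $\|u\|=\|u\|_0$. Test functions are measured by $\|\phi\|'=\sup_v\|\phi(\cdot,v)\|_{L^{p'}_x}$. The symbol $\lesssim$ hides a constant that depends only on fixed parameters.

Let $\Sch$ be the Schwartz space on $\T^3\times\R^3$. A \emph{regular solution} of \eqref{eq:B} is a nonnegative solution that is continuous with values in $\Sch$ for $t>0$, tends to $f_0$ in distributions as $t\to0$, and has the same total energy as $f_0$.

\subsection{Cauchy theory and convergence to equilibrium}
The spectral gap $\lambda_*>0$ is defined in Theorem~\ref{th:lin} below.

\begin{theo}\label{th:main}
Let $k>\gamma+2s$, $k\ne2$. For every small enough $\eps_1>0$ there is $\eps_0>0$ with the following property. If $f_0\ge0$ satisfies \eqref{eq:norm} and $\|f_0-\mu\|_{\infty,k}\le\eps_0$, then \eqref{eq:B} has exactly one global regular solution such that
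\[
\sup_{t>0}\|f(t)-\mu\|_{\infty,k}\le\eps_1 .
\]
For every $0<\lambda<\lambda_*$, it satisfies
\[
\|f(t)-\mu\|_{\infty,k}\le C_\lambda e^{-\lambda t}\qquad(t>0),
\]
and each seminorm of $f(t)-\mu$ in $\Sch$ is $O(e^{-\lambda t})$ for $t\ge1$. If $k>2$, then more precisely
\[
\|f(t)-\mu\|_{\infty,k}\le C_\lambda e^{-\lambda t}\,\|f_0-\mu\|_{\infty,k}.
\]
\end{theo}

When $\gamma+2s<2$, data that are small in $E^\infty_2$ are covered by taking any $k\in(\gamma+2s,2)$. For $k<2$ the local energy density of $f_0$ may be unbounded, and all its moments of order above two may be infinite.

Theorem~\ref{th:main} improves the main theorem of H\'erau, Tonon and Tristani \cite{HTT}. They assume $\gamma<1$, $s<1/2$, and smallness of three $x$-derivatives in $L^2$ with a weight of order larger than $21/2+\gamma+22s$. Their space embeds in $E^\infty_3$. They also ask for a theory in spaces of type $L^2_vL^\infty_x$ with polynomial weight. Such data are covered here, since $L^2_vL^\infty_x(\jb v^q)\subset E^\infty_k$ for $q>k+3/2$.

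Let us compare with the other known results. Global solutions near $\mu$ were first built with Gaussian weights, in Sobolev spaces \cite{GS,AMUXY} and later in the Wiener algebra in $x$ \cite{DLSS}. Alonso, Morimoto, Sun and Yang \cite{AMSY1} treated all $s\in(0,1)$ with two $x$-derivatives and a large polynomial weight; see \cite{CHJ} for soft potentials. For data in $L^\infty_{x,v}$ with a large polynomial weight, existence is due to the same authors \cite{AMSY2} and to Silvestre and Snelson \cite{SS}. Both papers leave uniqueness open. For $0<\gamma\le1$, the small solutions of \cite{SS} are regular in our sense, so Theorem~\ref{th:main} shows that they are unique.

The uniqueness theorems that we know for rough inhomogeneous data concern soft potentials. Those of \cite{HST,DS} require some continuity in $x$. The closest work is that of Chen, Nguyen and Yang \cite{CNY}, who prove well-posedness in a scaling-critical space for $\gamma+2s\le0$, with large weights. For hard spheres, Gualdani, Mischler and Mouhot \cite{GMM} reached $L^1_vL^\infty_x(\jb v^k)$ with $k>2$. Theorem~\ref{th:main} contains the non-cut-off analogue of their perturbative result when $\gamma+2s\le2$, and it goes below $k=2$ when $\gamma+2s<2$. Uniqueness at finite energy appears to be new even for spatially homogeneous data near $\mu$. It is known with cut-off \cite{MW}, whereas the results without cut-off that we know need more moments or a derivative \cite{FM,DM,Hey}.

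The theorem has the following limits. Uniqueness is proved among regular solutions that stay close to $\mu$, not among all weak solutions. The constant $\eps_0$ is not explicit. We do not prove that the $E^\infty_2$ norm itself stays small. Finally, $\gamma+2s$ is the order of the moment that bounds the diffusion coefficient in $Q(f,\cdot)$, but we do not claim that this threshold is necessary.

\subsection{Strategy of the proof}
For $k>2$ the proof rests on a maximal regularity estimate, in the spirit of \cite{DG}. It loses neither derivatives nor weights, and it needs no regularity in $x$.

For $k<2$ the linear weighted estimates fail, because particles of high speed produce moments of order $k$. Two observations replace them. First, a particle of speed $R$ travels a distance $R^{1-\gamma}\ge1$ between two large deflections, so its position spreads over the whole torus. This reduces the $L^\infty_x$ estimates to $L^1_x$ estimates, which follow from positivity and conservation of energy. Second, the dangerous terms in the equation for the difference of two solutions cancel exactly for the weight $\jb v^2$. This cancellation is the one used with cut-off by Mischler and Wennberg \cite{MW}.

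\subsection{Regularization properties}
At speed $R$ and after a time $R^{-\gamma}\rho^{2s}$, grazing collisions spread the velocity over a box of tangential size $R\rho$ and radial size $\rho+R\rho^2$. The tangential gain is the anisotropy known from \cite{GS,AMUXY,AHL}. The term $R\rho^2$ comes from the loss of speed in a deflection.

We freeze coefficients in $v$, as in Schauder theory and in \cite{CNY}. At large speed, however, we freeze them with respect to rotations and dilations instead of translations. The frozen equation is then a convolution on a Lie group. Its kernel is estimated by Nummelin's splitting \cite{Num}, a known way to obtain regularity in total variation \cite{BC}.

\subsection{Exponential decay of the linearized semigroup}
Let $\cL h=Q(\mu,h)+Q(h,\mu)$ and $\Lambda=\cL-v\cdot\nabla_x$. Let $\Pi_0$ be the projection on the span of $\mu,v_j\mu,|v|^2\mu$ that preserves total mass, momentum and energy.

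\begin{theo}\label{th:lin}
Let $\ell>2$. The operator $\Lambda$ generates a semigroup $S(t)$ on $E^1_\ell$, which is compact for $t>0$. Let $-\lambda_*$ be the supremum of the real parts of the eigenvalues of $\Lambda$ in $\ker\Pi_0$. Then $\lambda_*$ is positive and independent of $\ell$. For $\lambda<\lambda_*$ and $p\in\{1,\infty\}$,
\[
\|S(t)(1-\Pi_0)h\|_{p,\ell}\le Ce^{-\lambda t}\|h\|_{p,\ell}.
\]
Moreover $\lambda_*$ is at least any decay rate valid on a dense subspace of $\ker\Pi_0$, such as the rate in \cite{HTT}.
\end{theo}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects estimates on $Q$, and Section~\ref{sec:reg} contains the regularization estimates. Theorem~\ref{th:lin} is proved in Section~\ref{sec:lin} and Theorem~\ref{th:main} in Section~\ref{sec:nl}.

\section{Preliminaries on the collision operator}\label{sec:prelim}

\subsection{Grazing and non-grazing collisions}
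Set $\bb(d\theta)=2\pi b(\cos\theta)\sin\theta\,d\theta$ and $c_\theta=\cos(\theta/2)$. Fix $v_*$, and let $M_\theta\phi(v)$ be the mean of $\phi(v')$ over the $\sigma$ with deviation angle $\theta$. In polar coordinates centred at $v_*$, the operator $M_\theta$ is the mean over circles of angular radius $\theta/2$, composed with the dilation by $c_\theta$. Let $\check M_\theta$ be the same operator with the dilation by $1/c_\theta$. The operators
\[
\cA_{v_*}=|v-v_*|^\gamma\!\int(M_\theta-1)\,\bb(d\theta),\qquad
Q_{v_*}=|v-v_*|^\gamma\!\int(c_\theta^{-3-\gamma}\check M_\theta-1)\,\bb(d\theta)
\]
are transposes of each other, and $Q(f,g)=\int f(v_*)Q_{v_*}g\,dv_*$. We put $\cA_f=\int f(v_*)\cA_{v_*}dv_*$.

A superscript $\flat$ restricts the angular integral to $\theta\jb{v_*}\le1/10$, and $\sharp$ restricts it to the complement. In a $\flat$-collision, $|v'-v|\le\jb v/10$.

Let $Z,Z'$ range over the vector fields $\partial_{v_j}$ and $\Omega_j=(v\wedge\nabla_v)_j$, and let $\cD=v\cdot\nabla_v$. For $0<\rho\le1$ put
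\[
|u|_\rho=\|u\|+\rho\sum\|Zu\|+\rho^2\sum\|ZZ'u\|+\rho^2\|\cD u\|.
\]
Define $|\phi|'_\rho$ in the same way from $\|\cdot\|'$.

\begin{lem}\label{lem:flat}
Let $u$ be supported in $\{\jb v\le CR\}$, let $\chi=\chi(v)$, and put $W=R^\gamma\jb{v_*}^{k_0}$. Then
\begin{gather}
\|(c_\theta^{-3-\gamma}\check M_\theta-1)u\|\lesssim\min(1,\theta\jb{v_*}/\rho)^2\,|u|_\rho,\label{eq:taylor}\\
\|Q^\flat_{v_*}u\|\lesssim W\rho^{-2s}|u|_\rho,\qquad
|\langle Q^\flat_{v_*}u,\phi\rangle|\lesssim W\rho^{-2s}\|u\|\,|\phi|'_\rho,\label{eq:flat}\\
\|[Q^\flat_{v_*},\chi]u\|\lesssim W\rho^{-s}|\chi|'_1\,|u|_\rho.\label{eq:comm}
\end{gather}
\end{lem}

\begin{proof}
The rotations and dilations about $v_*$ are generated by $\Omega^*=\Omega-v_*\wedge\nabla_v$ and $\cD^*=\cD-v_*\cdot\nabla_v$. The circular mean $\mathsf m_r$ of radius $r$ is a contraction for $\|\cdot\|$ and $\|\cdot\|'$. It satisfies Darboux's equation $\partial_r(\sin r\,\partial_r\mathsf m_r)=\sin r\,\mathsf m_r\sum_j(\Omega_j^*)^2$. Since $1-c_\theta\le\theta^2$, we obtain
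\[
\|(\check M_\theta-1)u\|\lesssim\theta^2\Big(\Big\|\sum_j(\Omega^*_j)^2u\Big\|+\|\cD^*u\|\Big)\lesssim\theta^2\jb{v_*}^2\rho^{-2}|u|_\rho .
\]
The same bound holds for $M_\theta$ and for the primed norms. This gives \eqref{eq:taylor}, and integration in $\theta$ gives \eqref{eq:flat}.

For \eqref{eq:comm}, let $\check v$ range over the circle that defines $\check M_\theta$. Then
\[
[\check M_\theta,\chi]u=u\,(\check M_\theta-1)\chi+\text{mean of }\big(\chi(\check v)-\chi(v)\big)\big(u(\check v)-u(v)\big).
\]
The first term has norm $\lesssim\theta^2\jb{v_*}^2|\chi|_1'\|u\|$. Integrating along geodesics and rays, the second has norm
\[
\lesssim\theta\jb{v_*}\min(1,\theta\jb{v_*}/\rho)\,|\chi|'_1|u|_\rho\le(\theta\jb{v_*})^{1+s}\rho^{-s}|\chi|_1'|u|_\rho .
\]
It remains to integrate over $\theta\jb{v_*}\le1/10$.
\end{proof}

The $\sharp$-collisions have $\bb$-measure $O(\jb{v_*}^{2s})$, and $\jb{v'}\lesssim\jb v+\theta|v_*|$. Hence, for $\ell>2s$ and pointwise in $x$,
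\begin{equation}\label{eq:sharp}
\|Q^\sharp(f,g)\|_\ell\lesssim\iint|f_*|\,|g|\,\max(\jb v,\jb{v_*})^{\ell+\gamma}\min(\jb v,\jb{v_*})^{2s}\,dv\,dv_* .
\end{equation}
The bound holds for the gain and loss terms separately. It therefore extends to the norms $E^p_\ell$ by H\"older's inequality in $x$.

\subsection{Weighted inequalities}
Put $\Delta m(v,v_*)=\int(m'+m'_*-m-m_*)\,b\,d\sigma$. The following is a form of Povzner's inequality.

\begin{lem}\label{lem:povzner}
Let $g=g(v)\ge0$.

{\rm(i)} Let $m=\Psi(\jb v)>0$. Suppose that $\Psi(r)/r^\ell$ is nondecreasing for some $\ell>2$, and that $r|\Psi'|+r^2|\Psi''|\le K\Psi$. Then, with $c,C>0$ depending only on $\ell$, $K$ and the kernel,
\[
\int g\,|v-v_*|^\gamma\Delta m\,dv\le m(v_*)\big(C\|g\|_\gamma-c\|g\|_0\jb{v_*}^\gamma\big).
\]

{\rm(ii)} If $m=\jb v^\ell$ with $\ell\ge2$, then
\[
\cA_gm(v_*)+\|Q^\sharp_{v_*}g\|_\ell\le C\|g\|_{\ell+\gamma}\jb{v_*}^{k_0}+\one_{\ell>2}\,m(v_*)\big(C\|g\|_\gamma-c\|g\|_0\jb{v_*}^\gamma\big).
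\]
\end{lem}

\begin{proof}
(i) Suppose $|v|\ge|v_*|$. On the ball of radius $2\jb v$ we have $|\nabla^jm|\lesssim m(v)\jb v^{-j}$ for $j=1,2$. The azimuthal mean of $v'-v$ is $-\sin^2(\theta/2)(v-v_*)$. By Taylor's formula, the azimuthal mean of $(m'+m'_*-m-m_*)/m$ is $O(\theta^2)$. As $\jb{v_*}/\jb v\to0$, its upper limit is at most $\cos^\ell(\theta/2)+\sin^\ell(\theta/2)-1<0$. Fatou's lemma and symmetry give, for all $v$ and $v_*$,
\[
\Delta m\le\big(-c+C\one_{\{C^{-1}\le\jb v/\jb{v_*}\le C\}}\big)\max(m,m_*).
\]
We conclude with $|v-v_*|^\gamma\ge\jb{v_*}^\gamma-\jb v^\gamma$.

(ii) The left side is at most
\[
\int g\,|v-v_*|^\gamma\Big(\Delta m-\int_\flat(m'-m)\,b\,d\sigma+2m\int_\sharp b\,d\sigma\Big)dv .
\]
The last two terms in the bracket are $O(\jb{v_*}^{2s}m)$. If $\ell=2$, then $\Delta m=0$. If $\ell>2$, we use (i).
\end{proof}

We shall also use Kato's inequalities. For $g\ge0$ and smooth $w$,
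\begin{equation}\label{eq:kato0}
\operatorname{sgn}(w)\,Q(g,w)\le Q(g,|w|),\qquad-\one_{w<0}\,Q(g,w)\le Q(g,w_-)
\end{equation}
in distributions, and likewise for $Q^\flat$ and $Q^\sharp$. They are clear for cut-off kernels and pass to the limit.

\section{Regularization properties}\label{sec:reg}

\subsection{Functional spaces}
Fix $\kappa\in(0,1/2)$ and a largest weight $L$. Put
\[
\alpha=2s(1-\kappa),\qquad\beta=2s\kappa,\qquad\text{so that }\beta<s<\alpha<2s .
\]
We use three more parameters, chosen in this order: $R_0$ large, $\delta$ small and $\hbar$ small.

Let $(\chi_i)$ be a smooth nonnegative partition of unity in $v$, made of two families. The first is finite, with supports in balls of radius $\delta$ and centres $|v_i|\le R_0$. The second consists of radial functions supported in shells $\{\,|\,|v|/|v_i|-1|\le\delta\}$, where $|v_i|\ge R_0$. Let $\tilde\chi_i\le1$ equal $1$ on $\operatorname{supp}\chi_i$ and be supported in the corresponding set with $2\delta$. We arrange that each of these sets meets a number of others that is bounded independently of $\delta$, and that $|\chi_i|_1'+|\tilde\chi_i|'_1\le C_\delta$. Put $R_i=\jb{v_i}$.

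We also need larger cut-offs $\zeta_i$, with $|\zeta_i|'_1$ bounded independently of $\delta$. In the first family, $\zeta_i=1$ for $|v|\le2R_0$ and $\zeta_i=0$ for $|v|\ge4R_0$. In the second, $\zeta_i=1$ for $|v|/|v_i|\in[1/2,2]$ and $\zeta_i=0$ for $|v|/|v_i|\notin[1/4,4]$.

With $\rho_a=2^{-a}\hbar$ for integers $a\ge0$, define two norms of Besov type:
\[
\|u\|_+=\inf_{u=\sum u_a}\ \sup_a2^{a\alpha}|u_a|_{\rho_a},\qquad
\|F\|_-=\sup_a\ \sup_{|\phi|'_{\rho_a}\le1}2^{-a\beta}|\langle F,\phi\rangle| .
\]
Clearly $\|u\|\lesssim\|u\|_+$ and $\|F\|_-\le\|F\|$. Multiplication by $\chi(v)$ has norm at most $\|\chi\|_\infty+C\hbar|\chi|'_1$ in both.

By \eqref{eq:flat}, $|\langle Q^\flat_{v_*}u_a,\phi\rangle|\lesssim W\max(\rho_a,\rho_{a'})^{-2s}|u_a|_{\rho_a}|\phi|'_{\rho_{a'}}$. We sum this bound, and \eqref{eq:comm}, over $a$. For $u$ supported in $\{\jb v\le CR\}$ this gives
\begin{equation}\label{eq:besov}
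\|Q^\flat_{v_*}u\|_-\lesssim W\hbar^{-2s}\|u\|_+,\qquad
\|[Q^\flat_{v_*},\chi]u\|\lesssim W\hbar^{-s}|\chi|'_1\|u\|_+ .
\end{equation}

On a time interval $(0,T)$, put $\omega_i(t)=(\hbar^{-2s}R_i^\gamma t)^{1-\kappa}$ and
\begin{gather*}
\|u\|_{\X_\ell}=\sum_iR_i^\ell\sup_t\big(\|\chi_iu\|+\omega_i\|\chi_iu\|_+\big),\qquad
[u]_\ell=\sum_iR_i^\ell\sup_t\omega_i\|\chi_iu\|,\\
\|F\|_{\Y_\ell}=\hbar^{2s}\sum_iR_i^{\ell-\gamma}\sup_t\omega_i\|\chi_iF\|_- .
\end{gather*}
We add a superscript $p$ when it matters. Equations and time integrals are understood in the sense of distributions.

\subsection{The frozen operators}
For the first family, let $A$ range over the translations of $\R^3$. For the second, let $A$ range over the group $\mathsf H$ of matrices $e^\xi O$ with $\xi\in\R$ and $O\in SO(3)$. Define
\[
\cA^{(i)}\phi(Av_i)=\cA^\flat_\mu(\phi\circ A)(v_i).
\]
This makes sense because $\cA_\mu^\flat$ commutes with rotations. Explicitly, $\mu(v_*)$ is replaced by
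\[
\mu_i(v,v_*)=\mu(v_*-v+v_i),\qquad\text{respectively}\qquad
\mu_i(v,v_*)=r^{-3-\gamma}\mu(v_*/r),\quad r=|v|/|v_i| .
\]
In the angular truncation, $\jb{v_*}$ is replaced by $\jb{v_*-v+v_i}$, respectively $\jb{v_*/r}$. This change of truncation is a bounded perturbation. Thus the transpose $Q^{(i)}$ of $\cA^{(i)}$ satisfies, for $w$ supported in $\operatorname{supp}\zeta_i$,
\begin{equation}\label{eq:frozen}
Q^{(i)}w=\int Q^\flat_{v_*}\big(\mu_i(\cdot,v_*)w\big)\,dv_*+\mathcal E_iw,\qquad\|\mathcal E_iw\|\lesssim R_i^\gamma\|w\|.
\end{equation}
On $\operatorname{supp}\zeta_i$, the function $\mu_i$ and its derivatives along $Z$ and $\cD$ decay rapidly in $v_*$. On $\operatorname{supp}\tilde\chi_i$ we have $|\mu_i-\mu(v_*)|\le C_N\delta\jb{v_*}^{-N}$ for all $N$.

Let $P_t$ be the Markov semigroup generated by $R_i^{-\gamma}(v\cdot\nabla_x+\cA^{(i)})$, and let $P_t^*$ be its transpose. They commute with translations in $x$ and are contractions for $\|\cdot\|'$ and $\|\cdot\|$, respectively.

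\begin{lem}\label{lem:model}
There are $R_0$ and $t_*>0$ with the following property. Let $0<\alpha'<2s$, $0<t\le t_*$ and $\rho=t^{1/2s}$. Then $\zeta_iP_t^*w=\sum_{a\ge0}w_a$ and $\zeta_iP_t\phi=\sum_{a\ge0}\phi_a$, where
\[
|w_a|_{2^{-a}\rho}\lesssim2^{-a\alpha'}\|w\|,\qquad|\phi_a|'_{2^{-a}\rho}\lesssim2^{-a\alpha'}\|\phi\|' .
\]
The constants do not depend on $i$ or $\delta$.
\end{lem}

\begin{proof}
\emph{The first family.} Here $R_0$ is regarded as fixed. The velocity is a L\'evy process $V_t$. By Carleman's representation, its L\'evy measure is at least $c|w|^{-3-2s}dw$ for $|w|\le c$. We split off the independent part with L\'evy measure $c|w|^{-3-2s}\one_{|w|\le c\rho}\,dw$. For this part, the law of $(\int_0^tV_\tau\,d\tau/(t\rho),V_t/\rho)$ does not depend on $t$. Its characteristic function is $\exp(-\int_0^1\psi(\tau\eta_1+\eta_2)d\tau)$, where $\psi$ is smooth with derivatives of polynomial growth and $\psi(\eta)\ge c|\eta|^{2s}-C$. So it has a Schwartz density. Hence $\nabla_v^jP_t$ and $\nabla^j_vP_t^*$ have norm $O(\rho^{-j})$, and the term $a=0$ suffices.

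\emph{The second family.} Put $R=|v_i|\ge R_0$, and change the unit of time by a bounded factor so that $R$ replaces $R_i$. To a $\flat$-collision $Re_3\mapsto v'$ we associate the matrix
\[
J=e^\xi\exp(\omega\otimes e_3-e_3\otimes\omega)\in\mathsf H,\qquad\omega\perp e_3,\quad RJe_3=v'.
\]
Let $A_t=e^{\xi_t}O_t$ be the L\'evy process on $\mathsf H$ that is multiplied on the right by these jumps, with intensity $R^{-\gamma}|Re_3-v_*|^\gamma b\,\mu(v_*)\,d\sigma\,dv_*$. Put $X_t=\int_0^tA_\tau e_3\,d\tau$. Then $(X_t,A_t)$ is a L\'evy process on the group $\mathsf G=\R^3\rtimes\mathsf H$, with product $(X,A)(X',A')=(X+AX',AA')$.

Its law is invariant under conjugation by the group $\mathsf K$ of rotations about $e_3$. Let $\pi_t$ be this law convolved with the Haar measure of $\mathsf K$. Then $\pi_t*\pi_{t'}=\pi_{t+t'}$ and
\begin{equation}\label{eq:rep}
P_t\phi(x,RAe_3)=\int\phi(x+R^{1-\gamma}AX',RAA'e_3)\,\pi_t(dX',dA').
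\end{equation}
Put $d_\rho=\rho^2+\rho/R$, so that $\rho^2\le d_\rho\le2\rho$. An element $Y$ of the Lie algebra consists of a translation $y$, a rotation vector $\varpi$ and a dilation $\xi$. With $\rho=t^{1/2s}$, we measure it by
\[
\|Y\|_t=\frac{|y_\perp|}{t\rho}+\frac{|y_3|}{td_\rho}+\frac{|\varpi|}\rho+\frac{|\xi|}{d_\rho}.
\]

\emph{Step 1: size of the process.} Let $w=v'/R-e_3$. The identity $(v'-Re_3)\cdot(v'-v_*)=0$ gives
\[
e^{2\xi}=1-|w|^2+2v_*\cdot w/R .
\]
We have $|w|\le\theta\jb{v_*}$, and the azimuthal mean of $w$ is $O(\theta^2\jb{v_*})$. Consider the jumps with $\theta\le r\le1$. Their second moments are $O(r^{2-2s})$ for $\omega$ and $O(r^{-2s}d_r^2)$ for $\xi$. The drift that they give to $O_t$ and $\xi_t$ is $O(r^{2-2s})$; for $O_t$ we use the symmetry $\omega\mapsto-\omega$. By Doob's inequality, the process built from these jumps satisfies
\begin{equation}\label{eq:doob}
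\mathbb E\sup_{\tau\le t}\big(|O^r_\tau-I|^2/r^2+|\xi^r_\tau|^2/d_r^2\big)\lesssim tr^{-2s}\qquad(t\le r^{2s}).
\end{equation}
The other jumps have rate $O(r^{-2s})$. Hence $\bar O=\sup_{\tau\le t}|O_\tau-I|$ satisfies $\mathbb P(\bar O>r)\lesssim(\rho/r)^{2s}$. The real L\'evy process $\xi_t$ has bounded jumps and bounded characteristics. So all exponential moments of $\bar\xi=\sup_{\tau\le t}|\xi_\tau|$ are bounded.

\emph{Step 2: a smooth minorant.} We claim that $\pi_t\ge\psi_t$, where $\psi_t\ge0$ is a smooth density of mass at least $c>0$. Moreover, its left and right derivatives of order at most two, along vectors with $\|Y\|_t\le1$, are bounded in $L^1$.

In this step only, define $\rho$ by $t=\epsilon\rho^{2s}$. Since $\epsilon$ will be fixed, this changes $\|\cdot\|_t$ by a bounded factor. Call a jump large if $\theta>\rho/2$. Large jumps have rate $O(\rho^{-2s})$ and are independent of the others. By \eqref{eq:doob}, with probability at least $1/2$ the others keep $|O-I|\le\epsilon^{1/4}\rho$ and $|\xi|\le\epsilon^{1/4}d_\rho$ on $[0,t]$. We work on this event.

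Let $|v_*|\le2$, with $R$ large and $\rho$ small. The jumps with $\rho/2\le|\omega|\le2\rho$ are large, and their intensity in the variables $(v_*,\omega)$ has density $\gtrsim\rho^{-2-2s}$. The identity in Step 1 determines $\xi$ as a smooth function of $(\omega,v_*/R)$, with
\[
\xi=-\tfrac12|\omega|^2+v_*\cdot\omega/R+O\big((\rho+R^{-1})d_\rho\big),\qquad|\nabla_\omega\xi|\lesssim d_\rho/\rho .
\]

Consider the paths with exactly four large jumps: one pair during $[0,\epsilon t]$ and one pair during $[t/2,t/2+\epsilon t]$. In each pair we require
\begin{align*}
&\text{first jump:}&&|v_*+e_1|\le\epsilon,\quad\omega=\rho(1+q_3+q_1,\,q_2),\\
&\text{second jump:}&&|v_*-e_1|\le\epsilon,\quad\omega=-\rho(1+q_3,\,q_4),\quad|q_4|\le\epsilon .
\end{align*}
Let $q,q'\in\R^3$ be the parameters $(q_1,q_2,q_3)$ of the two pairs, and freeze all other variables. For $z=A_\tau e_3-e_3$ and for $z=X_t/t-e_3$, we use the coordinates $(z_\perp/\rho,z_3/d_\rho)$. Put $\vartheta=\rho^2/d_\rho\in[0,1]$ and
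\[
\Psi(q)=-\tfrac\vartheta2\big((1+q_3+q_1)^2+q_2^2+(1+q_3)^2\big)-(1-\vartheta)(2+2q_3+q_1).
\]
Up to $O(\epsilon^{1/4}+\rho+R^{-1})$, the velocities after the first and second pairs are
\[
V=\big(q_\perp,\ \Psi(q)-\tfrac\vartheta2|q_\perp|^2\big),\qquad
V'=\big(q_\perp+q_\perp',\ \Psi(q)+\Psi(q')-\tfrac\vartheta2|q_\perp+q'_\perp|^2\big).
\]
With the same error, the endpoint $(X_t,A_te_3)$ has coordinates $((V+V')/2,V')$.

Since $\partial_3\Psi(0)=-2$, this polynomial map of $(q,q')$ is a diffeomorphism on a small ball $\mathbb B$, uniformly in $\vartheta$. Choose $\epsilon$, $1/R_0$ and then $t_*$ small. By degree theory, the image of $\mathbb B$ under the true endpoint map contains a ball $\mathbb B'$ of fixed radius. This ball does not depend on the frozen variables.

The true map is uniformly Lipschitz. Indeed, a derivative in $q$ or $q'$ of a later velocity $U=A_\tau e_3$ has the form $\xi U+\varpi\wedge U$, with $|\xi|\lesssim d_\rho$ and $|\varpi|\lesssim\rho$, and $|U_\perp|\lesssim\rho$. So the image of Lebesgue measure on $\mathbb B$ dominates a fixed multiple of Lebesgue measure on $\mathbb B'$. Integrating over the frozen variables, the law of the endpoint does too.

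Take for $\psi_t$ a small bump supported in $\mathbb B'$, uniform along $\mathsf K$. The right and left translations by $Y$ move $(X,U)=(X,Ae_3)$ with velocities
\[
\big(Ay,\ (O\varpi)\wedge U+\xi U\big),\qquad\big(y+\varpi\wedge X+\xi X,\ \varpi\wedge U+\xi U\big).
\]
Because $\rho^2\le d_\rho\le2\rho$, these are bounded in our coordinates on the support of $\psi_t$. So are their derivatives along the same fields. This proves the claim.

\emph{Step 3: splitting.} For $g\in\mathsf G$, let $\mathsf a(g)$ be the maximum of $\|\mathrm{Ad}(g^{\pm1})Y\|_t$ over all $Y=(0,\varpi,\xi)$ with $\|Y\|_t\le1$. For such $Y$,
\[
\mathrm{Ad}(X,A)Y=\big(-(O\varpi)\wedge X-\xi X,\ O\varpi,\ \xi\big).
\]
For $\tau\le t$, both $X_\tau$ and $A_\tau^{-1}X_\tau$ have norm at most $te^{2\bar\xi}$. Their transverse parts have norm at most $2te^{2\bar\xi}\bar O$. So $\mathsf a(X_\tau,A_\tau)\lesssim e^{2\bar\xi}(1+\bar O/\rho)$. Fix $\alpha''\in(\alpha',2s)$. Step 1 and H\"older's inequality give
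\begin{equation}\label{eq:Ad}
\int\mathsf a^{\alpha''}d\pi_\tau\lesssim1\qquad(\tau\le t).
\end{equation}

Given $a\ge0$, choose an integer $n\approx1+a$ with $(1-c)^n\le4^{-a}$. Write $\pi_{t/n}=\psi_{t/n}+\nu$ with $\nu\ge0$. Then
\[
\pi_t=\nu^{*n}+\sum_{j=0}^{n-1}\pi_{t/n}^{*(n-1-j)}*\psi_{t/n}*\nu^{*j},\qquad\nu^{*j}\le\pi_{t/n}^{*j}.
\]
Let $\pi^a$ be the sum over $j$, with $\nu^{*j}$ restricted to $\{\mathsf a\le2^a\}$. By \eqref{eq:Ad}, the mass of $\pi_t-\pi^a$ is $O(n2^{-a\alpha''})$.

Take a right derivative of $\pi^a$ along a unit vector $Y=(0,\varpi,\xi)$. It falls on $\psi_{t/n}$ as a derivative along $\mathrm{Ad}(g)Y$, where $g$ is the variable of $\nu^{*j}$. The norms $\|\cdot\|_t$ and $\|\cdot\|_{t/n}$ differ by a power of $n$. So the second right derivatives of $\pi^a$ have $L^1$ norm $O(n^N2^{a(2-\alpha'')})$ for a fixed $N$.

Put $\pi^{-1}=0$ and $\sigma_a=\pi^a-\pi^{a-1}$, so that $\pi_t=\sum\sigma_a$. For $j=0$ and $j=2$, the right derivatives of $\sigma_a$ of order $j$ have norm $O(2^{a(j-\alpha')})$. The case $j=1$ follows from the Landau--Kolmogorov inequality. Using the first factor $\psi_{t/n}$ instead of the last gives a second decomposition, with the same bounds for left derivatives.

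\emph{Step 4: conclusion.} Replace $\pi_t$ by $\sigma_a$ in \eqref{eq:rep}, and average over the choice of $A$. The resulting operator has norm at most $\|\sigma_a\|_{L^1}$ for $\|\cdot\|'$. A left-invariant field of $\mathsf H$ applied after this operator becomes a left derivative of $\sigma_a$. Applied before it, the field becomes a right derivative.

On $\operatorname{supp}\zeta_i$, the fields $\Omega_j$, $\cD$ and $R\partial_{v_j}$ are combinations of left-invariant fields with uniformly smooth coefficients. The $\Omega_j$ involve only rotations. At scale $r=2^{-a}\rho$ we have $r/R\le d_r$, $r^2\le d_r$ and $d_r\le2^{-a}d_\rho$. So each factor $rZ$ or $r^2\cD$ is $2^{-a}$ times a bounded combination of unit vectors for $\|\cdot\|_t$. The left bounds give the estimate on $\phi_a$. By transposition, the right bounds give the estimate on $w_a$.
\end{proof}

\subsection{The damped equation}
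Consider the problem
\begin{equation}\label{eq:damped}
(\tr)u-Q^\flat(\mu,u)+\hbar^{-2s}\jb v^\gamma u=F,\qquad u|_{t=0}=u_0 .
\end{equation}

\begin{prop}\label{prop:G}
For $\delta$ and then $\hbar$ small enough, there is a linear solution operator $u=\cG(u_0,F)$ of \eqref{eq:damped} such that
\[
\|u\|_{\X_\ell}\lesssim\|u_0\|_\ell+\|F\|_{\Y_\ell}
\]
for $k_0\le\ell\le L$ and $p\in\{1,\infty\}$, uniformly in $T$.
\end{prop}

\begin{proof}
In this proof, constants do not depend on $\delta$ or $\hbar$ unless we indicate it.

\emph{Step 1: the frozen problem.} Let $w_i$ be the solution, given by Duhamel's formula, of
\[
(\tr-Q^{(i)}+\hbar^{-2s}R_i^\gamma)w_i=\chi_iF,\qquad w_i(0)=\chi_iu_0 .
\]
We claim that
\begin{equation}\label{eq:wi}
\sup_t\big(\|w_i\|+\omega_i\|\zeta_iw_i\|_+\big)\lesssim\|\chi_iu_0\|+\hbar^{2s}R_i^{-\gamma}\sup_t\omega_i\|\chi_iF\|_- .
\end{equation}
In the time variable $\tau=\hbar^{-2s}R_i^\gamma t$, the semigroup is $\mathsf S(\tau)=e^{-\tau}P^*_{\hbar^{2s}\tau}$. Put $r_\tau=\min(1,\tau)^{1/2s}$, and fix $\alpha'\in(\alpha,2s)$. Lemma~\ref{lem:model} and the semigroup property give
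\begin{equation}\label{eq:M1}
\zeta_i\mathsf S(\tau)w=\sum_{2^{-a}\le r_\tau}w_a,\qquad|w_a|_{\rho_a}\lesssim e^{-\tau}(2^{-a}/r_\tau)^{\alpha'}\|w\|.
\end{equation}
This handles the initial datum.

Let $G=\zeta_iG$. The decomposition of $\zeta_iP_t\phi$ and the inequality $\alpha'>\beta$ give $\|\mathsf S(\tau)G\|\lesssim e^{-\tau}r_\tau^{-\beta}\|G\|_-$. Write $\mathsf S(\tau)=\mathsf S(\tau/2)^2$. Then \eqref{eq:M1} holds for $\mathsf S(\tau)G$, with $r_\tau^{-\beta}\|G\|_-$ in place of $\|w\|$.

Now suppose $\|G(\tau)\|_-\le\tau^{\kappa-1}$, and let $w=\int_0^\tau\mathsf S(\sigma)G(\tau-\sigma)d\sigma$. Then
\[
\|w\|\lesssim\int_0^\tau e^{-\sigma}\min(1,\sigma)^{-\kappa}(\tau-\sigma)^{\kappa-1}d\sigma\lesssim1 .
\]
The $a$-th piece of $\zeta_iw$ has $|\cdot|_{\rho_a}$ norm at most a constant times
\[
\int_0^\tau\one_{2^{-a}\le r_\sigma}\,e^{-\sigma}\,2^{-a\alpha'}r_\sigma^{-\alpha'-\beta}(\tau-\sigma)^{\kappa-1}d\sigma\lesssim\tau^{\kappa-1}2^{-a\alpha}.
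\]
For $\sigma<\tau/2$ we used $\alpha'+\beta>2s$. For $\sigma>\tau/2$ we bounded $2^{-a\alpha'}r_\sigma^{-\alpha'-\beta}$ by $2^{-a\alpha}r_\sigma^{-2s}$. This proves \eqref{eq:wi}.

\emph{Step 2: the parametrix.} The function $u=\sum\tilde\chi_iw_i$ satisfies the required bound. It solves \eqref{eq:damped} with source $F+\sum\mathcal R_i$, where, with $w=\zeta_iw_i$,
\[
\mathcal R_i=\tilde\chi_iQ^{(i)}w-Q^\flat(\mu,\tilde\chi_iw)+\hbar^{-2s}(\jb v^\gamma-R_i^\gamma)\tilde\chi_iw .
\]
By \eqref{eq:frozen}, $\chi_j\mathcal R_i$ is the sum of
\[
\int Q^\flat_{v_*}\big((\mu_i-\mu(v_*))\chi_j\tilde\chi_iw\big)dv_*+\hbar^{-2s}(\jb v^\gamma-R_i^\gamma)\chi_j\tilde\chi_iw
\]
and of a remainder. The remainder consists of $\chi_j\tilde\chi_i\mathcal E_iw$ and of commutators of $Q^\flat_{v_*}$ with $\chi_j\tilde\chi_i$ and with $\chi_j$.

The displayed part vanishes except for a number of indices $j$ that is bounded independently of $\delta$. By \eqref{eq:besov}, its $\|\cdot\|_-$ norm is at most $(C\delta+C_\delta\hbar)\hbar^{-2s}R_i^\gamma\|w\|_+$. The remainder vanishes except for $C_\delta$ indices $j$, all with $R_j\approx R_i$. Its norm is at most $C_\delta\hbar^{-s}R_i^\gamma\|w\|_+$. Hence
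\[
\Big\|\sum\mathcal R_i\Big\|_{\Y_\ell}\le(C\delta+C_\delta\hbar^s)\big(\|u_0\|_\ell+\|F\|_{\Y_\ell}\big).
\]
We choose $\delta$ and then $\hbar$ so that the factor is at most $1/2$. A Neumann series concludes the proof.
\end{proof}

From now on $\delta$ and $\hbar$ are fixed. Call $u$ \emph{admissible} if $u\in L^1(0,T;E^1_\gamma)$ and each $\chi_iu$ belongs to $L^1(0,T;B^s_{1,\infty}(\R^3_v;L^1_x))$. Since $\alpha>s$, all elements of $\X_\ell$ with $\ell\ge k_0$ are admissible.

\begin{lem}\label{lem:kato}
Let $u$ be an admissible solution of $(\tr)u=Q^\flat(\mu,u)+F$. Let $\ell\ge0$ and $m=\jb v^\ell$. Suppose $u_0\in E^1_\ell$, $u\in L^1_tE^1_{\ell+\gamma}$ and $F\in L^1_tE^1_\ell$. Then there is a function $\sg$ with $|\sg|\le1$ and $\sg u=|u|$ such that
\[
\|u(t)\|_{1,\ell}\le\|u_0\|_{1,\ell}+\int_0^t\!\!\iint\big(|u|\,\cA^\flat_\mu m+\sg Fm\big).
\]
In particular, admissible solutions of \eqref{eq:damped} satisfy $\|u(t)\|_{1,0}\le\|u_0\|_{1,0}+\int_0^t\|F\|_{1,0}$, and they are unique.
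\end{lem}

\begin{proof}
Mollification in $x$ commutes with the equation, so we may assume that $u$ is smooth in $x$. Now mollify in $v$ with a kernel $\varphi_\epsilon$. The commutator with the transport term is $O(\epsilon)$ in $L^1_{\rm loc}$. By translation invariance of $Q$, the commutator with $Q^\flat(\mu,\cdot)$ is
\[
\int Q^\flat_{v_*}(\varphi_{\epsilon,v_*}*u)\,dv_*,\qquad\varphi_{\epsilon,v_*}(z)=\varphi_\epsilon(z)\big(\mu(v_*-z)-\mu(v_*)\big),
\]
plus a term that is $O(\epsilon)$ in $L^1_{\rm loc}$ and comes from the shift of the angular truncation.

Locally in $v$, the norm of $\varphi_{\epsilon,v_*}*u$ in $B^{2s}_{1,1}$ is at most $C_N\epsilon^{1-s}\jb{v_*}^{-N}\|u\|_{B^s_{1,\infty}}$. We apply \eqref{eq:flat} to its Littlewood--Paley pieces and find that the commutator tends to $0$ in $L^1_{\rm loc}$. Apply \eqref{eq:kato0} to the mollified function and pass to the limit, with $\sg$ a weak limit of the signs. This gives $(\tr)|u|\le Q^\flat(\mu,|u|)+\sg F$. We test with $m\chi(v/n)$, where $\chi$ is a cut-off, and let $n\to\infty$. For the last assertion, take $\ell=0$.
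\end{proof}

\subsection{Bilinear estimates}
The part of $\Lambda$ that is missing from \eqref{eq:damped} is
\[
\cJ u=\hbar^{-2s}\jb v^\gamma u+Q^\sharp(\mu,u)+Q(u,\mu).
\]

\begin{lem}\label{lem:bil}
Let $k_0<k'\le\ell\le L$ and $1/p=1/p_1+1/p_2$. Then
\begin{gather}
\|\cJ u\|_{\Y_\ell}\lesssim[\cJ u]_{\ell-\gamma}\lesssim[u]_\ell,\label{eq:J}\\
\|Q(f,g)\|_{\Y^p_\ell}\lesssim\sup_t\|f\|_{p_1,k'}\,\|g\|_{\X^{p_2}_\ell}+\|f\|_{\X^{p_1}_\ell}\sup_t\|g\|_{p_2,k'} .\label{eq:bil}
\end{gather}
\end{lem}

\begin{proof}
A $\flat$-collision connects only patches with comparable $R_i$. So \eqref{eq:besov} and H\"older's inequality in $x$ bound $Q^\flat(f,g)$ by the first term of \eqref{eq:bil}. By \eqref{eq:flat}, $\|\chi_iQ^\flat(u,\mu)\|\le C_NR_i^{-N}\|u\|_{k_0}$ for all $N$.

For $Q^\sharp$, put $\ell_1=\ell-\gamma\kappa>2s$, so that $[G]_{\ell-\gamma}\approx\sum R_i^{\ell_1}\sup_tt^{1-\kappa}\|\chi_iG\|$. Let $\overline R$ and $\underline R$ be the larger and the smaller of $R_j$ and $R_{j'}$. Apply \eqref{eq:sharp} with the two weights $\ell_1\pm\eta$, where $\eta>0$ is small. This gives
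\[
R_i^{\ell_1}\|\chi_iQ^\sharp(\chi_jf,\chi_{j'}g)\|\lesssim\min(R_i/\overline R,\overline R/R_i)^\eta\,\overline R^{\,\ell_1+\gamma}\,\underline R^{2s}\,\|\chi_jf\|\,\|\chi_{j'}g\| .
\]
Put the factor $t^{1-\kappa}$ on the function that lives at speed $\overline R$, and sum over $i,j,j'$. We obtain
\[
[Q^\sharp(f,g)]_{\ell-\gamma}\lesssim\sup_t\|f\|_{k'}[g]_\ell+[f]_\ell\sup_t\|g\|_{k'} .
\]
This completes \eqref{eq:bil}. When one of $f,g$ is $\mu$, the same sum gives \eqref{eq:J}, because $\mu$ decays rapidly.
\end{proof}

Let $u\in\X_\ell$ solve $\partial_tu=\Lambda u+F$, with $k_0<\ell\le L$. By uniqueness, $u=\cG(u_0,F+\cJ u)$. Hence
\begin{equation}\label{eq:master}
\|u\|_{\X_\ell}\lesssim\|u_0\|_\ell+\|F\|_{\Y_\ell}+[u]_\ell .
\end{equation}
The indices $i$ for which $TR_i^\gamma$ is small contribute only a small multiple of $\|u\|_{\X_\ell}$ to $[u]_\ell$. Summing over the other indices, we get for every $\epsilon>0$
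\begin{align}
[u]_\ell&\le\epsilon\|u\|_{\X_\ell}+C_\epsilon T^{(\ell'-\ell)/\gamma}\|u\|_{\X_{\ell'}}&&(\ell<\ell'),\label{eq:split1}\\
[u]^1_\ell&\le\epsilon\|u\|_{\X^1_\ell}+C_\epsilon T^{(2-\ell)/\gamma}D(u)&&(\ell<2).\label{eq:split2}
\end{align}
Here $D(u)=\sup_{t\le T}\big(\|u\|_{1,2}+t^{2/\gamma}\|u\|_{1,4}\big)$, and we used $\omega_i\|\chi_iu\|_{1,0}\lesssim R_i^{-2}D(u)$.

\subsection{Regularization in the space variable}

\begin{lem}\label{lem:hypo}
Let $T\le1$ and $K=\|u\|_{\X_\ell}+\|(\tr)u\|_{\Y_\ell}$.

{\rm(i)} There are $\sigma>0$ and $N$ such that $\|u(t,\cdot+z)-u(t)\|_\ell\lesssim t^{-N}|z|^\sigma K$ for all $z\in\R^6$ with $|z|\le1$.

{\rm(ii)} If $p=\infty$, then $[u]^\infty_\ell\le\epsilon K+C_\epsilon[u]^1_\ell$ for every $\epsilon>0$.
\end{lem}

\begin{proof}
Put $R=R_i$, $u_i=\chi_iu$ and $F_i=R^{-\gamma}\chi_i(\tr)u$. Use the variables $\tilde t=R^\gamma t$, $\tilde x=R^{\gamma-1}x$ and $\tilde v=v/R$. The torus now has side $R^{\gamma-1}\le1$, and we keep its normalized measure.

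Let $\Gamma_\tau$ be the semigroup of $\Delta_{\tilde v}-\tilde v\cdot\nabla_{\tilde x}$. Its kernel is Gaussian, with scales $\tau^{3/2}$ in $\tilde x$ and $\tau^{1/2}$ in $\tilde v$. Where $\jb v\approx R$, the fields $Z$ and $\cD$ are bounded combinations of $\nabla_{\tilde v}$. Conversely, $|\nabla_{\tilde v}w|\lesssim\sum|Zw|+|\cD w|$. For $\tau\le1$ this gives
\begin{gather*}
\|\Gamma_\tau F_i\|\lesssim\tau^{-\beta/2}\|F_i\|_-,\\
\|\Gamma_\tau\Delta_{\tilde v}u_i\|\lesssim\sum_a2^{-a\alpha}\min(\tau^{-1},\tau^{-1/2}4^a)\|u_i\|_+\lesssim\tau^{\alpha/4-1}\|u_i\|_+ .
\end{gather*}
Let $K_i(t)$ be the supremum of $\|u_i\|_++\|F_i\|_-$ over $[t/2,t]$. Then $\sum R_i^\ell\sup_t\omega_iK_i\lesssim K$. For $\tau\le\min(1,\tilde t/2)$, Duhamel's formula with source $F_i-\Delta_{\tilde v}u_i$ gives
\[
\|u_i(t)-\Gamma_\tau u_i(t-\tau R^{-\gamma})\|\lesssim\tau^{\alpha/4}K_i(t).
\]

The operator $\nabla_{\tilde x,\tilde v}\Gamma_\tau$ has norm $O(\tau^{-3/2})$. Taking $\tau=t|z|^{1/3}/2$ proves (i).

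Because the side of the torus is at most $1$, the operator $\Gamma_\tau$ maps $E^1_0$ to $E^\infty_0$ with norm $O(\tau^{-9/2})$, uniformly in $R$. We use this for $\tilde t\ge2\tau$. For $\tilde t\le2\tau$ we have $\omega_i\lesssim\tau^{1-\kappa}$. Taking $\tau$ small proves (ii).
\end{proof}

\section{Exponential decay of the linearized semigroup}\label{sec:lin}

\subsection{Construction of the semigroup}
Let $P$ be the orthogonal projection in $L^2_v(\mu^{-1/2})$ on the span of $\mu,v_j\mu,|v|^2\mu$. We use the following result of Gressman and Strain \cite{GS}. The operator $\cL$ is symmetric in $L^2_v(\mu^{-1/2})$. There is a Hilbert norm $\mathsf N(u)$, lying between $\|\mu^{-1/2}u\|_{H^s}$ and a polynomially weighted version of it, for which the form of $\cL$ is bounded and
\[
-\langle\cL u,u\rangle_{L^2_v(\mu^{-1/2})}\gtrsim\mathsf N((1-P)u)^2 .
\]
Put $\cH=L^2_{x,v}(\mu^{-1/2})$, and let $u_0\in\cH$. Galerkin's method with Fourier--Hermite functions gives a solution of $\partial_tu=\Lambda u$ such that
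\begin{equation}\label{eq:H}
\sup_t\|u(t)\|_\cH^2+\int_0^\infty\|\mu^{-1/2}(1-P)u\|_{L^2_xH^s_v}^2\,dt\lesssim\|u_0\|_\cH^2 .
\end{equation}
This solution is admissible, has all moments, and conserves $\Pi_0u$.

Let $\ell>2$, and let $u\in L^1_tE^1_{\ell+\gamma}$ be any admissible solution of $\partial_tu=\Lambda u+F$. Apply Lemma~\ref{lem:kato}, then $\sg Q^\sharp(\mu,u)\le Q^\sharp(\mu,|u|)$, and then Lemma~\ref{lem:povzner}(ii) with $g=\mu$. Since $k_0<\ell+\gamma$, we obtain
\begin{equation}\label{eq:L1}
\|u(t)\|_{1,\ell}+c\int_0^t\|u\|_{1,\ell+\gamma}\le\|u_0\|_{1,\ell}+\int_0^t\big(C\|u\|_{1,\ell}+\|F\|_{1,\ell}\big).
\end{equation}
So such solutions are unique. They define a semigroup $S(t)$ on $\cH$, which extends by density to $E^1_\ell$. It is strongly continuous, as one sees by applying \eqref{eq:L1} to $S(t)u_0-u_0$ with $u_0\in C_c^\infty$.

By \eqref{eq:L1}, there is $\tau\le t$ with $\|S(\tau)u_0\|_{1,\ell+\gamma}\lesssim t^{-1}\|u_0\|_{1,\ell}$. Iteration and interpolation give, for $p=1$,
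\begin{equation}\label{eq:gen}
\|S(t)u_0\|_{p,\ell'}\le C_Tt^{-(\ell'-\ell)/\gamma}\|u_0\|_{p,\ell}\qquad(2<\ell\le\ell',\ 0<t\le T).
\end{equation}

The case $p=\infty$ follows from a general remark. Let $\mathsf T:E^1_\ell\to E^1_{\ell'}$ be bounded and commute with translations in $x$. Its modulus $|\mathsf T|$, the least positive operator that dominates it, has the same norm \cite{CK}. It also commutes with translations. If $U(v)=\|u(\cdot,v)\|_{L^\infty_x}$, then $|\mathsf Tu|\le|\mathsf T|U$, and the right side is independent of $x$. So $\mathsf T:E^\infty_\ell\to E^\infty_{\ell'}$ is bounded, with no larger norm.

\subsection{Maximal regularity}

\begin{prop}\label{prop:max}
Let $\max(k_0,2+\gamma\kappa)<\ell\le L$, $u_0\in E^p_\ell$ and $F\in\Y_\ell$. The equation $\partial_tu=\Lambda u+F$ has a unique solution in $\X_\ell$ with datum $u_0$, and
\[
\|u\|_{\X_\ell}\le C_T\big(\|u_0\|_\ell+\|F\|_{\Y_\ell}\big).
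\]
If $F=0$, then $u=S(t)u_0$.
\end{prop}

\begin{proof}
Put $\ell_1=\ell-\gamma\kappa>2$. Since $\X_\ell\subset L^1_tE^1_{\ell_1+\gamma}$, uniqueness follows from \eqref{eq:L1}. For existence, we take $u=u_1+u_2$, where
\[
u_1=\cG(u_0,F),\qquad G=\cJ u_1,\qquad u_2=\int_0^tS(t-\tau)G(\tau)\,d\tau .
\]
For small $\eta>0$, \eqref{eq:gen} gives
\[
\|\chi_iS(t)\chi_jw\|\lesssim\min_\pm(R_j/R_i)^{\ell_1\pm\eta}\,(1+tR_i^\gamma)^{-2}\|\chi_jw\| .
\]
Also $\int_0^t(1+(t-\tau)R_i^\gamma)^{-2}\tau^{\kappa-1}d\tau\lesssim R_i^{-\gamma}t^{\kappa-1}$. Summing over $i$ and $j$ and using \eqref{eq:J}, we get
\[
[u_2]_\ell\lesssim[G]_{\ell-\gamma}\lesssim\|u_1\|_{\X_\ell}.
\]

It remains to check that $u_2=\cG(0,G+\cJ u_2)$, since Proposition~\ref{prop:G} then gives the bound. If $G\in L^1_t\cH$, then $u_2$ is admissible by \eqref{eq:H}, and the identity follows from Lemma~\ref{lem:kato}. In general, truncate $G$ to bounded functions $G^n$ of compact support, with $|G^n|\le|G|$ and $G^n\to G$ in $L^1_tE^1_{\ell_1}$. By \eqref{eq:L1}, the corresponding $u_2^n$ converge to $u_2$ in $L^1_tE^1_{\ell_1+\gamma}$. So $G^n+\cJ u_2^n$ converges in $L^1$, and Lemma~\ref{lem:kato} lets us pass to the limit.

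The last assertion holds for $u_0\in\cH$ by uniqueness. It holds in general by density in $E^1_\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lin}}
Let $t>0$. By \eqref{eq:gen}, the image under $S(t)$ of the unit ball of $E^1_\ell$ has bounded moments of all orders. By Proposition~\ref{prop:max} and Lemmas~\ref{lem:bil} and~\ref{lem:hypo}(i), applied with $p=1$ and a large weight, translations are equicontinuous on this image. So $S(t)$ is compact.

Its growth bound on $\ker\Pi_0$ is therefore $-\lambda_*$, and each right half-plane contains finitely many eigenvalues. The eigenfunctions have all moments, so $\lambda_*$ does not depend on $\ell$.

Suppose that $\Lambda e=ze$, with $0\ne e\in\ker\Pi_0$ and $\operatorname{Re}z\ge0$. The spectral projection for the half-plane $\operatorname{Re}\ge0$ has finite rank. It therefore maps the dense subspace $\cH\cap\ker\Pi_0$ onto its range in $\ker\Pi_0$. Choose $u_0\in\cH\cap\ker\Pi_0$ with projection $e$. Then $S(t)u_0-e^{zt}e\to0$ in $E^1_\ell$.

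By \eqref{eq:H}, $(1-P)S(t)u_0\to0$ along a sequence of times tending to infinity. Hence $e=Pe$, and so $(z+v\cdot\nabla_x)e=0$. The Fourier coefficients of $e$ satisfy $(z+2\pi i\,n\cdot v)\hat e(n,v)=0$, so they vanish for $n\ne0$. Thus $e=\Pi_0e=0$, a contradiction. This proves $\lambda_*>0$.

The same finite-rank argument gives the last assertion of the theorem. The estimate for $p=\infty$ follows from the remark after \eqref{eq:gen}. \qed

\section{Cauchy theory for the Boltzmann equation}\label{sec:nl}

Fix $k$ as in Theorem~\ref{th:main}, and put $L=k+8$. If $k>2$, we take $\kappa$ so small that $k>2+\gamma\kappa$. We write $h=f-\mu$, so that
\[
\partial_th=\Lambda h+Q(h,h).
\]
Unless we say otherwise, $p=\infty$.

\subsection{Smooth solutions}
We begin with two inequalities, valid for $t>0$ for regular solutions with $\|h\|_k\le1/2$. The mass density of such a solution is at least $1/2$, and $\|f\|_\gamma$ is bounded. So Lemma~\ref{lem:povzner}(i) gives, for the weights $m$ of that lemma,
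\begin{equation}\label{eq:mom}
\frac d{dt}\iint fm\le C\iint fm-c\iint fm\jb v^\gamma .
\end{equation}

Next let $w=f_1-f_2$ be the difference of two such solutions, and put $g=(f_1+f_2)/2$. Then $(\tr)w=Q(g,w)+Q(w,g)$. By \eqref{eq:kato0} and Lemma~\ref{lem:povzner}(ii), for $\ell\in\{2,4\}$,
\begin{equation}\label{eq:diff}
\frac d{dt}\|w\|_{1,\ell}\le\one_{\ell=4}\big(C\|w\|_{1,4}-c\|w\|_{1,4+\gamma}\big)+CN_\ell(g)\,\|w\|_{1,k_0},
\end{equation}
where
\[
N_\ell(g)=\|g\|_{\infty,\ell+\gamma}+\sup_{v_*}\jb{v_*}^{-k_0}\|Q^\flat_{v_*}g\|_{\infty,\ell}.
\]
By \eqref{eq:flat}, $N_\ell(g)$ is bounded by the $E^\infty_{\ell+\gamma+2}$ norms of the $v$-derivatives of $g$ of order at most two. Gronwall's lemma with $\ell=4$ then shows that solutions which are continuous in $\Sch$ up to the initial time are unique.

\begin{prop}\label{prop:loc}
There is $\eps_2>0$ with the following property. Let $T\le1$, and let $0\le f_0\in\Sch$ satisfy $\|h_0\|_k+T^{8/\gamma}\|h_0\|_L\le\eps_2$. Then \eqref{eq:B} has a solution $0\le f\in C([0,T];\Sch)$, with $\|h\|_k\le1/2$. For every multi-index $j$,
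\[
\|\partial^j_{x,v}h(t)\|_L\le C_jt^{-N_j},
\]
where $C_j$ and $N_j$ do not depend on $f_0$ or $T$.
\end{prop}

\begin{proof}
\emph{Step 1: fixed point.} We use the norm $\|\cdot\|_{\X_k}+T^{8/\gamma}\|\cdot\|_{\X_L}$, and the analogous norms for data and sources. Apply Proposition~\ref{prop:max} with weight $L$, and then \eqref{eq:master} and \eqref{eq:split1} with weight $k$. This shows that the linear solution operator is bounded in these norms, uniformly in $T\le1$. By \eqref{eq:bil}, so is $Q$.

The contraction principle gives a unique small solution $h=\Phi(h_0)$ for all data in a small ball. The map $\Phi$ is analytic. Its derivatives are bounded on a smaller ball, uniformly in $T$.

\emph{Step 2: regularity.} We use the Galilean invariance, as in the parameter trick of \cite{Ang} and the iteration of increments in \cite{IS}. Let $t_1\in[0,T)$ and $z=(y,a)\in\R^6$. The function
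\[
f_z(t,x,v)=f(t,x+y+(t-t_1)a,v+a)
\]
solves the equation for $t>t_1$. Translations with $|a|\le1$ are uniformly bounded on $\X_\ell$, and $\mu(\cdot+a)-\mu=O(|a|)$ in that space. If $\eps_2$ and $|z|$ are small, uniqueness gives
\[
f_z-\mu=\Phi\big(f(t_1,\cdot+z)-\mu\big).
\]
Take $t_1=0$. Since $f_0\in\Sch$, the right side is smooth in $z$. So all derivatives of $f$ in $(x,v)$ are bounded in $E^\infty_L$ on $[0,T]$.

For the quantitative bound, suppose that $z\mapsto f(t_1,\cdot+z)\in E^\infty_L$ has a bounded $C^r$ norm. Here $r$ is either $0$, meaning the supremum norm, or not an integer. Then $z\mapsto f_z\in\X_L$ is $C^r$. By \eqref{eq:bil}, so is $z\mapsto(\tr)f_z=Q(f_z,f_z)\in\Y_L$.

Apply Lemma~\ref{lem:hypo}(i) to the finite differences of $f_z$ in $z$ of some order $n>r$. At any time $t_2>t_1$, the differences of $f(t_2)$ of order $n+1$ are then $O(|z|^{r+\sigma})$ in $E^\infty_L$. We may assume that $\sigma<1$ is irrational. So $z\mapsto f(t_2,\cdot+z)$ is $C^{r+\sigma}$. Its norm is bounded by a polynomial in the previous norm and in $(t_2-t_1)^{-1}$. Starting from $r=0$, finitely many steps inside $(0,t)$ give the stated bound.

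\emph{Step 3: positivity.} Write $Q(f,f)=Q(f_+,f)-Q(f_-,f)$. By \eqref{eq:kato0}, and by bounding $-Q^\sharp(f_-,f_-)$ by its loss term,
\[
-\one_{f<0}Q(f,f)\le Q(f_+,f_-)+|Q^\sharp(f_-,f_+)|+|Q^\flat(f_-,f)|+Cf_-\jb v^\gamma\!\int f_-(v_*)\jb{v_*}^{k_0}dv_* .
\]
Integrate against $\jb v^4$. Lemma~\ref{lem:povzner}(ii), \eqref{eq:flat} and Step 2 give $\frac d{dt}\|f_-\|_{1,4}\le C_f\|f_-\|_{1,4}$. Hence $f\ge0$.

\emph{Step 4: decay.} For $\ell\ge3$, the weights $m_n=\jb v^\ell/(1+\jb v^{\ell-3}/n)$ satisfy the assumptions of Lemma~\ref{lem:povzner}(i) uniformly in $n$. They grow only like $\jb v^3$, so \eqref{eq:mom} is justified for them. Letting $n\to\infty$, we find that all moments of $f$ are bounded on $[0,T]$. Interpolation with Step 2 shows that $f$ is bounded in $\Sch$. By the equation, it is continuous there.
\end{proof}

\subsection{A priori estimates}

\begin{prop}\label{prop:apriori}
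Let $\eps_1$ be small enough. Let $f$ be a regular solution on $(0,T]$, $T\le1$, with total energy at most $4$ and $\sup_t\|h\|_k\le\eps_1$. Put $\bar k=\max(k,2)$. Then
\begin{gather}
\|f(t)\|_{1,\ell}\le C_\ell t^{-(\ell-\bar k)/\gamma}\qquad(\ell\ge\bar k),\label{eq:a1}\\
\|h\|_{\X_k}\lesssim\liminf_{t\to0}\|h(t)\|_k+\one_{k<2}\,T^{(2-k)/\gamma},\label{eq:a2}\\
\|h(t)\|_\ell+\sum_iR_i^\ell\,\omega_i(t)\|\chi_ih(t)\|_+\lesssim t^{-(\ell-k)/\gamma}\qquad(k\le\ell\le L),\label{eq:a3}\\
\|\partial^j_{x,v}h(t)\|_L\le C_jt^{-N_j}.\label{eq:a4}
\end{gather}
In particular, these solutions are uniformly bounded in $\Sch$ for $t\ge t_0>0$.
\end{prop}

\begin{proof}
The moment of order $\bar k$ is bounded. So \eqref{eq:a1} follows from \eqref{eq:mom} and H\"older's inequality.

Take any $t_0>0$ as the origin of time. Then $h\in\X_\ell$ for $k\le\ell\le L$. By \eqref{eq:bil}, the $\Y_\ell$ norm of $Q(h,h)$ is $\lesssim\eps_1\|h\|_{\X_\ell}$, and that of $(\tr)h$ is $\lesssim\|h\|_{\X_\ell}$. Now \eqref{eq:master} and Lemma~\ref{lem:hypo}(ii) give, after absorbing the small terms,
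\begin{equation}\label{eq:key}
\|h\|_{\X_\ell}\lesssim\|h(t_0)\|_\ell+[h]^1_\ell .
\end{equation}

If $k<2$, then $D(h)\lesssim1$ by \eqref{eq:a1}. So \eqref{eq:split2} gives $\|h\|_{\X_k}\lesssim\|h(t_0)\|_k+T^{(2-k)/\gamma}$. If $k>2$, Proposition~\ref{prop:max} gives $\|h\|_{\X_k}\lesssim\|h(t_0)\|_k$. Let $t_0\to0$ and apply Fatou's lemma to the sum over $i$. This proves \eqref{eq:a2}.

By \eqref{eq:a1}, $\|\chi_ih(t)\|_{1,0}\le C_NR_i^{-k}(1+tR_i^\gamma)^{-N}$ for all $N$. Hence $[h]^1_\ell\lesssim t_0^{-(\ell-k)/\gamma}$ on the interval $(t_0,2t_0)$. Suppose that $\|h(t)\|_\ell\lesssim t^{-(\ell-k)/\gamma}$ for all $t$, which is true for $\ell=k$. Then \eqref{eq:key} on $(t/2,t)$ gives \eqref{eq:a3} for this $\ell$. The second term in \eqref{eq:a3} controls $t^{1-\kappa}\|h(t)\|_{\ell+\gamma(1-\kappa)}$. Induction and interpolation in $\ell$ therefore give \eqref{eq:a3} in the whole range.

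By \eqref{eq:a3}, Proposition~\ref{prop:loc} applies on $[(1-\epsilon)t,t]$ for a fixed small $\epsilon$. By uniqueness of smooth solutions, this gives \eqref{eq:a4}. The last assertion follows by interpolating \eqref{eq:a1} and \eqref{eq:a4}.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:uniq}
Let $\eps_1$ be small enough. Two regular solutions with the same datum, with total energy at most $4$ and with $\sup_t\|h\|_k\le\eps_1$, coincide.
\end{prop}

\begin{proof}
By uniqueness of smooth solutions, it is enough to prove this on a short interval $(0,T)$. Let $w$ and $g$ be as in \eqref{eq:diff}, and put $\bar h=g-\mu$. Then
\[
\partial_tw=\Lambda w+Q(\bar h,w)+Q(w,\bar h),\qquad w(0)=0 .
\]
By \eqref{eq:a2}, both perturbations are small in $\X_k$ when $\eps_1$ and $T$ are small. If $k>2$, Proposition~\ref{prop:max} and \eqref{eq:bil} give $w=0$. From now on, assume $k<2$.

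\emph{Step 1: size of the coefficient.} Using one fixed value of $\kappa$, choose $N$ such that \eqref{eq:a4} holds with $N_j\le N$ for $|j|\le2$. That statement does not involve $\kappa$. We may therefore keep $N$ and now decrease $\kappa$, at the price of decreasing $\eps_1$. Fix $k'\in(k_0,k)$, and take $\kappa$ so small that
\[
\varsigma:=\frac{k-k'}\gamma-N\vartheta>0,\qquad\text{where }\vartheta=\frac\beta{2-\alpha}.
\]
By \eqref{eq:taylor}, the norm of $(c_\theta^{-3-\gamma}\check M_\theta-1)u$ is bounded by a constant times both $(\theta\jb{v_*})^\alpha\|u\|_+$ and $(\theta\jb{v_*})^2|u|_1$. Since $(1-\vartheta)\alpha+2\vartheta=2s$, integration in $\theta$ gives
\[
\|Q^\flat_{v_*}(\chi_i\bar h)\|\lesssim R_i^\gamma\jb{v_*}^{k_0}\,\|\chi_i\bar h\|_+^{1-\vartheta}\,|\chi_i\bar h|_1^\vartheta .
\]
Let $\ell\in\{2,4\}$. By \eqref{eq:a3} with weight $\ell+\gamma\kappa$, and by \eqref{eq:a4},
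\[
\sum_iR_i^{\ell+\gamma}\|\chi_i\bar h\|_+\lesssim t^{-1-(\ell-k)/\gamma},\qquad\sum_iR_i^{\ell+\gamma}|\chi_i\bar h|_1\lesssim t^{-N}.
\]
H\"older's inequality gives $N_\ell(g)\lesssim t^{-1-(\ell-k)/\gamma-N\vartheta}$.

\emph{Step 2: the difference is small in a low weight.} By \eqref{eq:a1}, the number $D=D(w)$ on $(0,T)$ is finite. On $(0,t)$, apply \eqref{eq:master}, \eqref{eq:bil} and \eqref{eq:split2} with weight $k'$. We take $p=1$ for $w$ and $p=\infty$ for $\bar h$. After absorbing the small terms, we get
\[
\|w(t)\|_{1,k'}\lesssim t^{(2-k')/\gamma}D .
\]
Together with Step 1, this gives
\begin{equation}\label{eq:src}
N_\ell(g)\,\|w\|_{1,k_0}\lesssim D\,t^{\varsigma-1-(\ell-2)/\gamma}\qquad(\ell=2,4).
\end{equation}

\emph{Step 3: conclusion.} Both solutions are nonnegative, tend weakly to $f_0$, and have the energy of $f_0$. So their energies are tight in $v$ as $t\to0$. With Step 2, this gives $\|w(t)\|_{1,2}\to0$. Now \eqref{eq:diff} with $\ell=2$ and \eqref{eq:src} yield $\|w(t)\|_{1,2}\lesssim Dt^\varsigma$.

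Put $y=t^{2/\gamma}\|w\|_{1,4}$, which is bounded. For any $K>0$,
\[
\jb v^{4+\gamma}\ge(K/t)\jb v^4-(K/t)^{1+2/\gamma}\jb v^2 .
\]
With $K$ large, \eqref{eq:diff} with $\ell=4$ and \eqref{eq:src} give
\[
y'\le-y/t+Ct^{-1}\|w\|_{1,2}+CDt^{\varsigma-1}\le-y/t+CDt^{\varsigma-1}.
\]
Integrating $(ty)'$ from $0$, we find $y\lesssim Dt^\varsigma$. Altogether $D\le CT^\varsigma D$, so $D=0$ for small $T$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th:main}}
Uniqueness is Proposition~\ref{prop:uniq}. It remains to construct the solution and prove its decay. We take $\eps_1\le\eps_2/2$.

\emph{Short times.} Choose $T_0\le1$ and then $\eps_0$ so that \eqref{eq:a2} gives $\sup_{t\le T_0}\|h\|_k\le\eps_1/2$ whenever $\liminf_{t\to0}\|h(t)\|_k\le2\eps_0$. Let $\chi$ be a cut-off and $\varphi_n$ a sequence of mollifiers in $(x,v)$. Put
\[
f_0^n=\big(\mu+\chi(v/n)h_0\big)*\varphi_n .
\]
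Then $0\le f_0^n\in\Sch$ and $f^n_0\to f_0$ in $E^1_2$. Also $\limsup\|f_0^n-\mu\|_k\le\|h_0\|_k$.

Proposition~\ref{prop:loc} gives a smooth solution $f^n$. As long as $\|h^n\|_k\le\eps_1$ and $t\le T_0$, \eqref{eq:a2} improves this bound to $\eps_1/2$. Moreover \eqref{eq:a3} bounds $\|h^n\|_L$, so Proposition~\ref{prop:loc} continues the solution. Thus $f^n$ exists on $[0,T_0]$ for large $n$.

By Proposition~\ref{prop:apriori}, a subsequence converges in $\Sch$, locally uniformly for $t>0$, to a solution $f\ge0$. This limit satisfies $\|h\|_k\le\eps_1/2$ and has the mass, momentum and energy of $f_0$. Because $\|f^n\|_{k_0}$ is bounded, the functions $t\mapsto\langle f^n(t),\phi\rangle$ are uniformly Lipschitz for each $\phi\in C_c^\infty$. So $f$ has datum $f_0$ and is a regular solution. If $k>2$, \eqref{eq:a2} also gives $\sup_{t\le T_0}\|h\|_k\lesssim\|h_0\|_k$.

\emph{Smallness at time $T_0$.} Put $\ell=k$ if $k>2$, and $\ell=L$ if $k<2$. We claim that $\|h(T_0)\|_\ell$ is as small as we wish when $\eps_0$ is small. For $k>2$ we have just seen this. For $k<2$, take a sequence of data satisfying \eqref{eq:norm} with $\|h_0\|_k\to0$. As above, a subsequence of the solutions converges in $\Sch$, for $t>0$, to a regular solution with datum $\mu$. By Proposition~\ref{prop:uniq}, this limit is $\mu$. The claim follows.

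\emph{Large times.} Fix $0<\lambda<\lambda_*$. By Theorem~\ref{th:lin}, there is $T_1$ such that $S(T_1)(1-\Pi_0)$ has norm at most $\frac12e^{-\lambda T_1}$ on $E^\infty_\ell$.

Suppose that $\|h(t_0)\|_\ell$ is small enough at some time $t_0\ge T_0$. Proposition~\ref{prop:max}, \eqref{eq:bil} and the continuation argument above extend the solution to $[t_0,t_0+T_1]$, with $\|h\|_{\X_\ell}\le C\|h(t_0)\|_\ell$. Since $\Pi_0h=0$, they also give
\[
\|h(t_0+T_1)\|_\ell\le\big(\tfrac12e^{-\lambda T_1}+C\|h(t_0)\|_\ell\big)\|h(t_0)\|_\ell\le e^{-\lambda T_1}\|h(t_0)\|_\ell .
\]
We fix $\eps_0$ using one value of $\lambda$, and iterate. The solution is global, stays within $\eps_1$ of $\mu$, and satisfies $\|h(t)\|_\ell\lesssim e^{-\lambda(t-T_0)}\|h(T_0)\|_\ell$.

For any other $\lambda<\lambda_*$, the smallness needed for the iteration is reached after a bounded time, and we start again from there. This proves the decay estimates in $E^\infty_k$. Finally, Proposition~\ref{prop:apriori}, applied on unit time intervals, bounds $f$ in $\Sch$ uniformly for $t\ge1$. Interpolation gives the decay of every seminorm, at every rate below $\lambda_*$. \qed

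\end{document}
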